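# The mass function of the adhesion model in higher dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the clusters formed by the adhesion model in $\mathbb R^d$, $d\ge2$, when the initial velocity is Gaussian with scaling exponent $H\in(-1,1)$. Vergassola, Dubrulle, Frisch and Noullez conjectured in 1994 that the number of small clusters follows the same power law as on the line. We prove that the number of clusters per unit volume with mass between $m$ and $2m$ is of exact order $m^{-H}\log^{d-1}(1/m)$. The conjectured exponent is therefore correct, but the law is not a pure power. We also show that the clusters carry all the mass, and that the Lagrangian regular points have Hausdorff dimension $d\max(H,0)$. The analysis resolves each cluster from the top down into a sequence of splits, each determined by an optimization problem, and controls a growing collection of such problems simultaneously.

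*Some key words:* Adhesion Model; Burgers Turbulence; Convex Envelope; Hausdorff Dimension; Mass Function.

## 1 Introduction

The adhesion model of Gurbatov, Saichev and Shandarin (1989) describes the formation of large-scale structure in the universe. Matter starts uniformly distributed, moves inertially, and sticks on collision, so that its velocity solves the inviscid Burgers equation. A basic output of the model is the *mass function*, which counts the clusters of a given mass. For scale-invariant initial data, its rigorous study has largely been confined to one dimension.

Let the initial velocity be the gradient of a potential $\psi$ on $\mathbb R^d$. The state at time one is determined by the minimization problems
$$
\mathcal A(x)=\arg\min_{q\in\mathbb R^d}U_x(q),\qquad U_x(q)=\tfrac12|q|^2+\psi(q)-x\cdot q. \tag{1}
$$
As in Vergassola et al. (1994), mass is transported by the gradient of the convex envelope of $U_0$. The particles found at $x$ are thus those that started in $\operatorname{conv}\mathcal A(x)$. If this set has positive volume, we call it a *cluster* at $x$, and call its volume the *mass*.

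Write $N(m)$ for the number of clusters per unit volume with mass in $(m,2m]$. Suppose that $\psi$ is Gaussian and that the velocity fluctuations at scale $\ell$ are of order $\ell^H$. On the basis of simulations, Vergassola et al. conjectured that $N(m)$ scales as $m^{-H}$ for small $m$, whatever the dimension. Valageas and Bernardeau (2011) give further numerical evidence.

**Summary of the Main Contributions.** For every $d\ge2$ and $-1<H<1$ we prove that
$$
N(m)\asymp m^{-H}\log^{d-1}(1/m)\qquad(m\to0).
$$
This establishes the conjectured exponent and rules out a pure power law. The logarithm is due to elongated clusters: all ways of dividing the exponent of the mass among $d$ edges contribute comparably. We also prove that the mass distribution is purely atomic, and we find the dimension of the set of regular points.

The method resembles an idea of Radchenko and Mukherjee (2017). Their univariate convex clustering path is a sticky particle system in which the penalty parameter plays the role of time. They replace its bottom-up merges by top-down splits, each solving an optimization problem set by the earlier splits, and analyze all these problems at once. For $d\ge2$ clusters can fragment as time passes (Bernardeau and Valageas, 2010), so their equivalence does not carry over literally. We keep time fixed and split in order of decreasing spatial scale.

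**Connections to Related Work.** On the line, the Brownian case $H=1/2$ was analyzed by Sinai (1992) and solved exactly by Bertoin (1998). For white noise, $H=-1/2$, see Groeneboom (1989) and Avellaneda and E (1995). She, Aurell and Frisch (1992) conjectured that for $0<H<1$ the regular points have dimension $H$. Handa (1993) proved the lower bound and Molchan (2017) proved the conjecture. Theorem 1 extends this result to $\mathbb R^d$. Its proof borrows the use of Hölder continuity and of Cameron–Martin shifts from that line of work.

In higher dimensions, Albeverio, Molchanov and Surgailis (1994) treat smooth stationary potentials. A logarithmic factor is known for separable potentials $\sum_i\psi_i(q_i)$, whose clusters are products of intervals (see Valageas and Bernardeau, 2011). We know of no earlier proof of the small-mass exponent for isotropic scale-invariant data with $d\ge2$.

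Three further ingredients have precedents. Counting solutions by the area formula is the Kac–Rice method (Azaïs and Wschebor, 2009). Controlling ties by perturbing a criterion is the idea of the isolating lemma (Mulmuley, Vazirani and Vazirani, 1987), and the relation between shocks and nearly tied minima is familiar in physics (Le Doussal, 2010). Our ordering of the splits is a variant of the farthest-first traversal of Gonzalez (1985).

**Organization of the Paper.** Section 2 develops the splitting representation and its converse. Section 3 states the main results, and Section 4 discusses their scope. The proofs are in Section 5.

## 2 Splitting and Merging Procedures

Throughout, $d\ge2$, $-1<H<1$, $\beta=1+H$ and $Q=[0,1]^d$. We write $|B|$ for the volume of a set $B$. The letters $c$ and $C$ denote positive constants that may change from line to line.

### 2.1 The Model and Its Clusters

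We impose one condition on the spectral density $f$ of the potential.

**C1.** The function $f$ is even and measurable, and $c|\omega|^{-d-2\beta}\le f(\omega)\le C|\omega|^{-d-2\beta}$ for all $\omega\ne0$.

The isotropic self-similar model is $f(\omega)=|\omega|^{-d-2\beta}$. Its cosmological spectral index is $-1-2H$, which ranges over $(-3,1)$.

Let $W$ be the Fourier transform of a real white noise. For $g\in L^2$ with $g(-\omega)=\overline{g(\omega)}$, the variable $W(g)$ is real, centered and Gaussian, with variance $\int|g|^2$. The potential is the continuous version of
$$
\psi(q)=W(g_q),\qquad g_q(\omega)=\big(e^{i\omega\cdot q}-1-i\,\omega\cdot q\,1_{\{|\omega|\le1\}}\big)\sqrt{f(\omega)}. \tag{2}
$$
Adding an affine function to $\psi$ translates the positions $x$ and leaves the clusters unchanged, so the cutoff in (2) is immaterial. Almost surely $\psi(q)=o(|q|^2)$ at infinity (Section 5.1), so the minima in (1) are attained.

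**Proposition 1.** *Almost surely, every cluster is a simplex, and $\mathcal A(x)$ consists of its $d+1$ vertices. The limit*
$$
N(m)=\lim_{R\to\infty}\frac{\#\{\text{clusters at }|x|\le R\text{ with mass in }(m,2m]\}}{|\{x:|x|\le R\}|}
$$
*exists almost surely. If one vertex of each cluster is marked by a translation-covariant rule, then $N(m)$ is the expected number of clusters with mass in $(m,2m]$ and marked vertex in $Q$.*

Put $M(x)=\min U_x$ and, for compact $B$, put $M_B(x)=\min_BU_x$. These functions are concave, and hence locally Lipschitz and differentiable almost everywhere. Wherever one of them is differentiable, the corresponding minimizer is unique and equals minus the gradient.

### 2.2 Splitting Representation

At a coarse resolution the vertices of a cluster look like one point. The following procedure splits them off one at a time, from the largest scale to the smallest. Ties are broken lexicographically.

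> **Algorithm 1: Splitting Procedure**
>
> INITIALIZE: Find a closest pair of vertices, and label it $q_0,q_d$ in lexicographic order. Set $r_d=|q_d-q_0|$.
>
> REPEAT for $i=1,\dots,d-1$: Let $q_i$ maximize the distance to $\{q_0,\dots,q_{i-1}\}$ among the unlabeled vertices. Let $r_i$ be this distance.
>
> OUTPUT: The vertices $q_0,\dots,q_d$ and the integers $j_i$ with $\ell_i/2<r_i\le\ell_i$, where $\ell_i=2^{-j_i}$.

For every $i$, including $i=d$, the number $r_i$ is the distance from $q_i$ to the earlier vertices. Moreover $r_1\ge\dots\ge r_d$. By Hadamard's inequality, the mass is at most $\ell_1\cdots\ell_d$.

We attach a perturbation to each split. Put $\kappa=1/(8d)$. For each integer $j$, fix a grid of closed cubes of diameter $\kappa2^{-j}$. For $s=1,\dots,d$, fix a smooth function $0\le\chi_s\le1$ that equals one for $|q|\le3s\kappa$ and vanishes for $|q|\ge(3s+1)\kappa$. A *bump of level $j$*, attached to a cube of the $j$th grid with center $y$, is one of the $d$ functions
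$$
b(q)=2^{-j\beta}\chi_s\big(2^j(q-y)\big).
$$

**Definition 1.** A *pattern* $\pi$ is a sequence of bumps $b_1,\dots,b_d$, of levels $j_1\le\dots\le j_d$ and attached to cubes $B_1,\dots,B_d$, such that $b_i$ is constant on $B_l$ whenever $i\le l$. A cluster *has pattern* $\pi$ if Algorithm 1 outputs these levels and $q_i\in B_i$ for $1\le i\le d$.

Let $T$ be the lower triangular matrix whose entry $T_{li}$, for $i\le l$, is the value of $b_i$ on $B_l$. Its diagonal entries are $\ell_i^\beta$. Thus $\det T=2^{\beta n(\pi)}$, where $n(\pi)=j_1+\dots+j_d$. Define
$$
F_\pi(x)=\big(M_{B_l}(x)-M(x)\big)_{l=1}^d .
$$
Given $m>0$, let $G_\pi$ be the closed set of those $x$ for which there exist $a_0\in\mathcal A(x)\cap Q$ and minimizers $a_l$ of $U_x$ over $B_l$, $1\le l\le d$, such that

1. $\operatorname{dist}(a_l,\{a_0,\dots,a_{l-1}\})\le\ell_l$ for all $l$, and $|a_d-a_0|\le\ell_d$;
2. $|\det(a_1-a_0,\dots,a_d-a_0)|\le2\,d!\,m$;
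3. $|a_1-a_0|\ge\ell_1/2$ and $U_x(a_1)-U_x(a_0)\le\ell_1^\beta$.

**Proposition 2.** *Every cluster has a pattern. Suppose that a cluster at $x$ has pattern $\pi$, mass at most $2m$, and $q_0\in Q$. Then, for every $z\in[0,1]^d$, the potential $\psi+\sum_iz_ib_i$ satisfies $x\in G_\pi$ and $F_\pi(x)=Tz$.*

A cluster is thereby replaced by a chain of optimization problems. At any given level, the earlier solutions determine the next problem up to a bounded number of choices.

### 2.3 Merging Representation

In the opposite direction, we lower the criterion in $d$ places until the competing minima join in one cluster. Let $b_1,\dots,b_d$ be nonzero, nonnegative smooth functions with disjoint compact supports $S_i$. On the open set $\mathcal O=\{x:M_{S_i}(x)>M(x)\text{ for all }i\}$, define $\lambda=(\lambda_1,\dots,\lambda_d)$ by
$$
\frac1{\lambda_i(x)}=\max_{q\in S_i}\frac{b_i(q)}{U_x(q)-M(x)} . \tag{3}
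$$

**Proposition 3.** *Let $x\in\mathcal O$ and $a\in\mathcal A(x)$, and let $q_i$ be a maximizer in (3). Then $a,q_1,\dots,q_d$ all minimize $U_x-\sum_i\lambda_i(x)b_i$. The map $\lambda$ is locally Lipschitz, and almost everywhere on $\mathcal O$,*
$$
|\det D\lambda(x)|=\frac{|\det(q_1-a,\dots,q_d-a)|}{b_1(q_1)\cdots b_d(q_d)} .
$$

## 3 Main Results

### 3.1 Concentration of the Mass

Let $\mathcal C=\bigcup_x\mathcal A(x)$ be the contact set. Let $\mathcal R$ be the set of *regular points*, that is, of those $q$ with $\mathcal A(x)=\{q\}$ for some $x$. Put $H_+=\max(H,0)$.

**Theorem 1.** *Suppose that C1 holds. Almost surely, $\mathcal C$ and $\mathcal R$ have Hausdorff dimension $dH_+$, and the set of points that belong to no cluster has dimension at most $d-1+H_+$. In particular, the clusters carry all the mass.*

### 3.2 The Mass Function

**Theorem 2.** *Suppose that C1 holds. There are positive constants $c$, $C$ and $m_0$ such that*
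$$
c\,m^{-H}\log^{d-1}(1/m)\le N(m)\le C\,m^{-H}\log^{d-1}(1/m),\qquad0<m\le m_0 .
$$
*Further, let $\Lambda$ be a nonempty, relatively open subset of $\{\alpha\in[0,1]^d:\sum_i\alpha_i=1\}$. Count only the clusters with a vertex whose $d$ edges have lengths within a factor $C$ of $m^{\alpha_1},\dots,m^{\alpha_d}$, for some $\alpha\in\Lambda$. Then the lower bound still holds, with $c$ and $m_0$ depending on $\Lambda$.*

Clusters have disjoint interiors, so those of mass above $m_0$ have density at most $1/m_0$. Summing over dyadic ranges of mass gives the cumulative laws.

**Corollary 1.** *As $m\to0$, the density of clusters of mass above $m$ is of order $m^{-H}\log^{d-1}(1/m)$ if $H>0$, is of order $\log^d(1/m)$ if $H=0$, and is bounded if $H<0$. In all cases, the fraction of the mass held by clusters of mass at most $m$ is of order $m^{1-H}\log^{d-1}(1/m)$.*

For comparison, the heuristic of Press and Schechter (1974) gives the order $m^{(1-H)/d}$ for this fraction.

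**Remark.** At time $t$ the potential in (1) becomes $t\psi$. In the self-similar model, rescaling space by $L=t^{1/(1-H)}$ shows that the mass function is then of order $t^{-d}m^{-H}\log^{d-1}(L^d/m)$, uniformly for $m\le m_0L^d$.

Informally, Theorem 2 arises as follows. At distance $\ell$ from a minimizer, the criterion exceeds its minimum by about $\ell^{1+H}$, and moving $x$ changes this gap at rate $\ell$. A split at scale $\ell$ therefore contributes a factor $\ell^{-H}$ to the density of clusters. The $d$ splits together contribute $(\ell_1\cdots\ell_d)^{-H}\approx m^{-H}$, and there are about $\log^{d-1}(1/m)$ choices of dyadic scales with this product.

## 4 Discussion

Theorem 2 determines the order of the mass function. It does not show that $N(m)\,m^H/\log^{d-1}(1/m)$ converges in the self-similar model. That would seem to require the limiting law of the potential as seen from a minimizer.

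The proof obtains sharp logarithms by averaging over the scales of the splits. For $d=1$ the mass fixes the only scale, so the argument does not give matching bounds there. Gaussianity is used through the Cameron–Martin formula and moment bounds, while isotropy and exact self-similarity are not used at all.

## 5 Supplementary Material

### 5.1 Preliminaries

**Regularity.** Fix $\beta'\in(\max(\beta,1),2)$. Splitting the variance integral at $|\omega|=1$ gives
$$
\|\psi(q)-\psi(q')\|_{L^2}\le CR^{\beta'-1}|q-q'|+C|q-q'|^{\beta/2},\qquad|q|,|q'|\le R,\quad R\ge1 .
$$
By Kolmogorov's criterion, $\psi$ is locally Hölder of order $\beta/3$, and for every $p$,
$$
\Big\|\sup_{|q|\le R}|\psi(q)|\Big\|_{L^p}\le C_pR^{\beta'} . \tag{4}
$$
The Borel–Cantelli lemma then gives $\psi(q)=o(|q|^2)$. If $H>0$, the mean-square gradient has increments of order at most $|q-q'|^H$. In that case $\psi$ is $C^1$, and $\nabla\psi$ is locally Hölder of every order below $H$.

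**Stationarity.** Translating the white noise by $a$ replaces $\psi$ by $\psi(\cdot+a)$ plus an affine function. The same translation changes $|q|^2/2$ by an affine function. Hence the collection of sets $\mathcal A(x)$ is stationary and ergodic.

**Shifts.** For $b\in C_c^\infty$, write $b(q)=\int e^{i\omega\cdot q}\tilde b(\omega)\,d\omega$ and put
$$
u_b=\overline{\tilde b}\big/\sqrt f,\qquad\xi(b)=W(u_b),\qquad\|b\|=\|u_b\|_{L^2}.
$$
For $h\in C_c^\infty$, let $W^h(g)=W(g)+\int g\,\overline{u_h}$. Passing from $W$ to $W^h$ replaces $\psi$ by $\psi+h$ plus an affine function, and changes $\xi(b)$ by at most $\|b\|\|h\|$. The affine term does not affect any of the counts or volumes below. The Cameron–Martin formula states that, for measurable $Y\ge0$,
$$
\mathbb E\,Y(W^h)=\mathbb E\big[Y(W)\,e^{\xi(h)-\|h\|^2/2}\big]. \tag{5}
$$

**Area formula.** If $F$ is a locally Lipschitz map from an open subset of $\mathbb R^d$ to $\mathbb R^d$, and $G$ is a measurable subset of its domain, then (Evans and Gariepy, 1992, Section 3.3)
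$$
\int_{\mathbb R^d}\#\{x\in G:F(x)=z\}\,dz=\int_G|\det DF(x)|\,dx. \tag{6}
$$

**Lemma 1.** *Let $B$ be bounded and $\rho>0$. Consider the set of $x$ for which some $a\in B$ minimizes $U_x$ over the ball of radius $\rho$ about $a$. This set lies in a ball whose radius has all moments finite. In particular, $V=|\{x:\mathcal A(x)\cap Q\ne\emptyset\}|$ has all moments finite. Moreover, $\mathbb EV>0$.*

*Proof.* Comparing $a$ with $a+\rho x/|x|$ gives $\rho|x|\le U_0(a+\rho x/|x|)-U_0(a)$, and (4) applies. The sets $\{x:\mathcal A(x)\cap(Q+v)\ne\emptyset\}$, $v\in\mathbb Z^d$, cover $\mathbb R^d$ and have identically distributed volumes. Hence $\mathbb EV>0$. ∎

The next lemma provides the simultaneous control. Put $\tau=\min(\beta,2-\beta)$ and fix a large constant $C_0$. Say that $W(g)$ has *level $j$* if
$$
|g(\omega)|\le C_0|\omega|^{-d/2}\min\big(2^{-j}|\omega|,\,2^j/|\omega|\big)^\tau .
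$$
Let $2^{-j}\le\ell\le2^{1-j}$, let $e$ be a unit vector, and let $\chi$ range over a bounded subset of $C_c^\infty$. By C1, for every $y$ the variables
$$
\xi\Big(\ell^\beta\chi\big(\tfrac{\cdot-y}{\ell}\big)\Big)\qquad\text{and}\qquad\ell^{-\beta}\big(\psi(y+\ell e)+\psi(y-\ell e)-2\psi(y)\big) \tag{7}
$$
have level $j$. Indeed, their kernels are bounded by $C|\omega|^{-d/2}$ times $|\ell\omega|^{d+\beta}|\tilde\chi(\ell\omega)|$ and $\min(|\ell\omega|^{2-\beta},|\ell\omega|^{-\beta})$, respectively. In particular, all bumps have norm at most $C$.

**Lemma 2.** *Let $n\ge1$. Consider at most $e^{C_0n}$ families of variables with assigned levels. Suppose that each family has at most $C_0n$ members, and at most $C_0$ of any one level. Let $S$ be the largest sum of squares of a family. Then $\|S\|_{L^p}\le C_pn$ for every $p$.*

*Proof.* The sum over $j$ of $\min(2^{-j}|\omega|,2^j/|\omega|)^\tau$ is bounded uniformly in $\omega$, and each term has a bounded integral against $|\omega|^{-d}d\omega$. The covariance matrix of a family therefore has bounded absolute row sums, and so bounded eigenvalues. Its sum of squares $S'$ thus satisfies $\mathbb Ee^{cS'}\le e^{Cn}$. A union bound gives $\mathbb P(S>u)\le e^{Cn-cu}$. ∎

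### 5.2 Proof of Theorem 1

For $0\le k\le d-1$, let $\Sigma_k$ be the union of the sets $\operatorname{conv}\{q_0,\dots,q_k\}$, where $q_0,\dots,q_k$ are distinct points of a common $\mathcal A(x)$.

**Lemma 3.** *Almost surely, $\dim\Sigma_k\le k+(d-k)H_+$.*

#### Main Body of the Proof

Every point $q$ lies in $\operatorname{conv}\mathcal A(x)$ when $x$ is a subgradient at $q$ of the convex envelope of $U_0$. If this set is not a cluster, Carathéodory's theorem places $q$ in some $\Sigma_k$ with $k\le d-1$. Also, $\mathcal R\subset\mathcal C=\Sigma_0$. Lemma 3 therefore gives all the upper bounds.

For the lower bound we may assume $H>0$. The set $\mathcal A(x)$ is a singleton for almost every $x$, so $q\mapsto q+\nabla\psi(q)$ maps $\mathcal R$ onto a set of full measure. This map is locally Hölder of every order below $H$. Hence $\dim\mathcal R\ge dH$. ∎

#### Proof of Lemma 3

Fix $\gamma\in(H_+,1)$ and disjoint closed balls $D_0,\dots,D_k$. Let $D_i'$ be the concentric ball of half the radius. Countably many such choices cover all configurations, so it suffices to treat the part of $\Sigma_k$ with $q_i\in D_i'$. Choose $\phi_i\in C_c^\infty$ with disjoint supports and $\phi_i=1$ on $D_i$.

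For small $\epsilon$, let $y_i$ range over a maximal $\epsilon$-separated subset of $D_i'$. There are at most $C\epsilon^{-d(k+1)}$ tuples $\mathbf y=(y_0,\dots,y_k)$. Let $E_{\mathbf y}$ be the event that some $\mathcal A(x)$ contains points $q_i$ with $|q_i-y_i|\le\epsilon$ for all $i$. Let $V_{\mathbf y}$ be the volume of the set of $x$ such that, for every $i$, all minimizers of $U_x$ over $D_i$ lie within $4\epsilon$ of $y_i$, and
$$
|M_{D_i}(x)-M_{D_0}(x)|\le3\epsilon^{1+\gamma}. \tag{8}
$$

*Step 1: a shift turns $E_{\mathbf y}$ into a lower bound on $V_{\mathbf y}$.* Put
$$
h(q)=\epsilon^\gamma\sum_i\phi_i(q)\big(\epsilon^2+|q-y_i|^2\big)^{1/2}.
$$
A dyadic partition of unity about $y_i$ writes the $i$th term as a sum of functions $\epsilon^\gamma\rho\,\chi((q-y_i)/\rho)$. Here $\rho=\epsilon,2\epsilon,\dots$ is at most $C$, and the profiles $\chi$ lie in a bounded subset of $C_c^\infty$. By (7), each piece has norm at most $C\epsilon^\gamma\rho^{-H}$. Since $\gamma>H_+$, we get $\|h\|\le C$.

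Suppose that $E_{\mathbf y}$ occurs at $x$, and let $|v|\le\epsilon^\gamma/2$. For $q\in D_i$,
$$
U_{x+v}(q)+h(q)\ge M(x)-v\cdot y_i+\tfrac12\epsilon^\gamma|q-y_i| .
$$
At $q=q_i$ the left side is at most $M(x)-v\cdot y_i+2\epsilon^{1+\gamma}$. So, for the potential $\psi+h$ at position $x+v$, all minimizers over $D_i$ lie within $4\epsilon$ of $y_i$. If also $|v\cdot(y_i-y_0)|\le\epsilon^{1+\gamma}$ for all $i$, then (8) holds. These $v$ fill a volume of at least $c\epsilon^{\gamma d+k}$.

Put $p_{\mathbf y}=\mathbb P(V_{\mathbf y}\ge c\epsilon^{\gamma d+k})$. By (5) and Hölder's inequality, for every $\theta\in(0,1)$,
$$
\mathbb P(E_{\mathbf y})\le C_\theta\,p_{\mathbf y}^{1-\theta}. \tag{9}
$$

*Step 2: near ties have small volume.* Let $X_0$ be the set of $x$ for which a minimizer over $D_0$ lies in the concentric ball of three quarters of the radius. By Lemma 1, $|X_0|$ has all moments finite. For $z\in[0,1]^k$, define
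$$
Y_z=\big|\{x\in X_0:|M_{D_i}(x)-M_{D_0}(x)-z_i|\le3\epsilon^{1+\gamma}\text{ for }1\le i\le k\}\big| .
$$
With $h_z=\sum_{i\ge1}z_i\phi_i$ we have $Y_0(W)=Y_z(W^{h_z})$. Apply (5) and integrate over $z$ to get
$$
\mathbb EY_0\le(6\epsilon^{1+\gamma})^k\,\mathbb E\Big[|X_0|\exp\sum_{i\ge1}|\xi(\phi_i)|\Big]\le C\epsilon^{(1+\gamma)k}.
$$
Each $x$ contributes to a bounded number of the $V_{\mathbf y}$, so $\sum_{\mathbf y}V_{\mathbf y}\le CY_0$. Markov's inequality gives $\sum_{\mathbf y}p_{\mathbf y}\le C\epsilon^{-\gamma(d-k)}$.

*Step 3: covering.* By (9) and Hölder's inequality for sums,
$$
\sum_{\mathbf y}\mathbb P(E_{\mathbf y})\le C_\theta\,\epsilon^{-\gamma(d-k)-\theta d(k+1)} .
$$
Each tuple that occurs contributes a subset of the $\epsilon$-neighborhood of $\operatorname{conv}\{y_0,\dots,y_k\}$. This neighborhood is covered by $C\epsilon^{-k}$ balls of radius $\epsilon$. By Fatou's lemma, the dimension is almost surely at most $k+\gamma(d-k)+\theta d(k+1)$. Let $\theta\downarrow0$ and $\gamma\downarrow H_+$. ∎

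### 5.3 Proof of Theorem 2

#### Upper Bound

Let $m\le1/2$ and $n=\lfloor\log_2(1/m)\rfloor$. Let $\nu_\pi$ count the clusters with mass in $(m,2m]$, pattern $\pi$, and $q_0\in Q$. The mass of such a cluster is at most $2^{-n(\pi)}$. Propositions 1 and 2 therefore give
$$
N(m)\le\sum_{\pi:\,n(\pi)\le n}\mathbb E\nu_\pi. \tag{10}
$$

*Step 1: one pattern.* Put $w_i=1+|\xi(b_i)|$ and $w_\pi=w_1\cdots w_d$. We claim that
$$
\mathbb E\nu_\pi\le C\,m\,2^{\beta n(\pi)}\,\mathbb E\big[w_\pi|G_\pi|\big]. \tag{11}
$$
For $\mathbf k\in\{1,2,4,\dots\}^d$, let $E_{\mathbf k}$ be the event that $k_i\le w_i<2k_i$ for all $i$. Take $z\in\prod_i[0,1/k_i]$ and put $h_z=\sum_iz_ib_i$. The shift by $h_z$ changes each $\xi(b_i)$ by a bounded amount. So, for a suitable constant $C_1$, it maps $E_{\mathbf k}$ into
$$
E_{\mathbf k}'=\{k_i/C_1\le w_i\le C_1k_i\text{ for all }i\}.
$$
On $E_{\mathbf k}'$ we have $\xi(h_z)\le dC_1$. Proposition 2 and (5) now yield
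$$
\mathbb E\big[\nu_\pi1_{E_{\mathbf k}}\big]\le C\,\mathbb E\big[1_{E_{\mathbf k}'}\,\#\{x\in G_\pi:F_\pi(x)=Tz\}\big].
$$
Almost everywhere, the rows of $DF_\pi$ are $a_0-a_l$. Condition 2 gives $|\det DF_\pi|\le2\,d!\,m$ almost everywhere on $G_\pi$. Averaging over $z$ and using (6), we obtain
$$
\mathbb E\big[\nu_\pi1_{E_{\mathbf k}}\big]\le\frac{C\,m\,k_1\cdots k_d}{\det T}\,\mathbb E\big[1_{E_{\mathbf k}'}|G_\pi|\big].
$$
Since $\sum_{\mathbf k}k_1\cdots k_d\,1_{E_{\mathbf k}'}\le Cw_\pi$, the claim follows.

*Step 2: all patterns at once.* For integers $n'\le n$ and $r\ge0$, let $\Pi(n',r)$ be the set of patterns with $n(\pi)=n'$ and $\max(0,-j_1)=r$. Their levels lie in $[-r,n+dr]$. By condition 1, the associated points satisfy $|a_l|\le2d\,2^r$.

Let $\mathcal F_j(a)$ be the set of bumps of level $j$ whose cube lies within distance $2^{-j}$ of $a$. It has at most $C$ members. Define
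$$
\Xi_r=\sup_{|a|\le2d2^r}\ \sum_{j=-r}^{n+dr}\ \sum_{b\in\mathcal F_j(a)}\big(1+|\xi(b)|\big)^2 .
$$
Replace $a$ by a point of a $2^{-n-dr}$-net, and double the distance in the definition of $\mathcal F_j$. This bounds the supremum by a maximum over $e^{C(n+r)}$ families. By Lemma 2,
$$
\|\Xi_r\|_{L^p}\le C_p(n+r). \tag{12}
$$

Fix an $x$ at which $U_x$ has a unique minimizer over $\mathbb R^d$ and over every grid cube. Almost every $x$ has this property. Then $a_0$ is determined, and $a_l$ is determined by $b_l$. If $x\in G_\pi$, condition 1 forces
$$
b_l\in\bigcup_{i<l}\mathcal F_{j_l}(a_i)\quad(l<d),\qquad b_d\in\mathcal F_{j_d}(a_0).
$$

We sum $w_\pi$ over these patterns in $\Pi(n',r)$, starting with the last two bumps. Once $b_1,\dots,b_{d-2}$ are fixed, so are $a_0,\dots,a_{d-2}$ and $j_{d-1}+j_d$. Each choice of $b_{d-1}$ is then compatible with at most $C$ choices of $b_d$, and conversely. Since $w_{d-1}w_d\le w_{d-1}^2+w_d^2$, the sum of $w_{d-1}w_d$ is at most $C\Xi_r$. Each remaining sum, over $b_{d-2},\dots,b_1$ in turn, contributes a factor of at most $d\,\Xi_r$. Integrating over $x$ gives
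$$
\sum_{\pi\in\Pi(n',r)}w_\pi|G_\pi|\le C\,\Xi_r^{d-1}\,V. \tag{13}
$$

*Step 3: long edges.* Suppose that $r\ge1$ and that one of the sets $G_\pi$ in (13) is nonempty. Let $\bar a=(a_0+a_1)/2$. Since $a_0$ is a global minimizer, condition 3 gives
$$
2^{r\beta}\ge U_x(a_0)+U_x(a_1)-2U_x(\bar a)\ge\frac{4^r}{16}-4\sup_{|q|\le2d2^r}|\psi(q)| .
$$
By (4), this event has probability at most $C2^{-cr}$. Hölder's inequality, (12) and Lemma 1 now bound the expectation of the left side of (13) by $C(n+r)^{d-1}2^{-cr}$, for all $r\ge0$. Substituting in (10) and (11),
$$
N(m)\le Cm\sum_{n'\le n}2^{\beta n'}\sum_{r\ge0}(n+r)^{d-1}2^{-cr}\le C\,m^{1-\beta}n^{d-1}.
$$
This is the upper bound.

#### Lower Bound

*Step 1: the perturbations.* For small $m$, choose an integer $n$ and $\sigma\in[1,2)$ with $\sigma^d2^{-n}=\frac32\,d!\,m$. Put $\rho_j=\sigma2^{-j}$ for $0\le j\le n$. Let $e_1,\dots,e_d$ be the standard basis. Fix $0<\delta\le1/8$ such that every matrix whose $i$th column is within $2\delta$ of $e_i$, for each $i$, has determinant in $(2/3,4/3)$. Fix a smooth $0\le\chi\le1$ that equals one for $|q|\le\delta/2$ and vanishes for $|q|\ge\delta$.

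Divide $Q$ into cubes $Q_y$ with centers $y$ and side $2^{-An}$, where $A>6/\beta$ is a fixed integer. Define
$$
b_{y,j,i}(q)=\rho_j^\beta\,\chi\Big(\frac{q-y}{\rho_j}-e_i\Big),\qquad
\eta_{y,j,i}=\frac{\psi(y+\rho_je_i)+\psi(y-\rho_je_i)-2\psi(y)}{\rho_j^\beta}.
$$
For fixed $y$ and large $n$, functions with different indices $i$ have disjoint supports, and all the supports avoid $Q_y$.

*Step 2: most scales are good.* Let $\Omega_n$ be the event that both of the following hold:

- $\sum_{j,i}\big(\xi(b_{y,j,i})^2+\eta_{y,j,i}^2\big)\le K_0n$ for every $y$;
- $|\psi(q)-\psi(q')|\le2^{-2n}$ whenever $|q|,|q'|\le\sqrt d+3$ and $|q-q'|\le\sqrt d\,2^{-An}$.

By Lemma 2 and Hölder continuity, $\mathbb P(\Omega_n)$ is arbitrarily close to one when $K_0$ and $n$ are large. By Lemma 1, we can fix $K_0$ so that $\mathbb E[V1_{\Omega_n}]\ge\mathbb EV/2$ for all large $n$.

Let $\mathcal J$ be the set of integer vectors $\mathbf j$ with $\mathbf j/n\in\Lambda$. For large $n$ it has at least $cn^{d-1}$ elements. Let $\Gamma_{y,\mathbf j}$ be the event that $\Omega_n$ occurs and
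$$
|\xi(b_{y,j_i,i})|\le K,\qquad|\eta_{y,j_i,i}|\le K\qquad(1\le i\le d).
$$
On $\Omega_n$, for each $y$, at most $K_0n/K^2$ pairs $(j,i)$ violate one of these bounds. Each pair occurs in at most $(n+1)^{d-2}$ vectors of $\mathcal J$. For a large fixed $K$, it follows that
$$
\sum_{\mathbf j\in\mathcal J}1_{\Gamma_{y,\mathbf j}}\ge c\,n^{d-1}1_{\Omega_n}\qquad\text{for every }y. \tag{14}
$$

*Step 3: merging.* Fix $y$ and $\mathbf j\in\mathcal J$, and apply Proposition 3 with $b_i=b_{y,j_i,i}$. Let $X_y\subset\mathcal O$ be the set of $x$ for which $\mathcal A(x)$ is a single point $a\in Q_y$.

Take $x\in X_y$ and write $\rho=\rho_{j_i}$. For large $n$ we have $b_i(a+\rho e_i)=\rho^\beta$. Also $U_x(a-\rho e_i)\ge U_x(a)$. Hence, on $\Gamma_{y,\mathbf j}$,
$$
0<\lambda_i(x)\le\frac{U_x(a+\rho e_i)+U_x(a-\rho e_i)-2U_x(a)}{\rho^\beta}\le\rho^{2-\beta}+K+\frac{4\cdot2^{-2n}}{\rho^\beta}\le K+8 .
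$$
For any $a\in Q_y$ and $q_i\in S_i$, the choice of $\delta$ gives
$$
d!\,m<|\det(q_1-a,\dots,q_d-a)|<2\,d!\,m,\qquad\tfrac34\rho_{j_i}\le|q_i-a|\le\tfrac54\rho_{j_i}. \tag{15}
$$
Since $\prod_ib_i(q_i)\le Cm^\beta$, we get $|\det D\lambda|\ge cm^{-H}$ almost everywhere on $X_y$.

Let $\nu_{y,\mathbf j}$ be the number of $x$ for which $\mathcal A(x)$ meets each of $Q_y,S_1,\dots,S_d$. Put $h_z=\sum_iz_ib_i$. By Proposition 3, each $x\in X_y$ with $\lambda(x)=z$ is counted by $\nu_{y,\mathbf j}$ for the potential $\psi-h_z$. Thus (6) gives
$$
c\,m^{-H}|X_y|\,1_{\Gamma_{y,\mathbf j}}\le1_{\Gamma_{y,\mathbf j}}\int_{[0,K+8]^d}\nu_{y,\mathbf j}(W^{-h_z})\,dz .
$$
On $\Gamma_{y,\mathbf j}$, the shifted values of $|\xi(b_i)|$ are at most a constant $K'$. Apply (5) to $Y=\nu_{y,\mathbf j}\,1\{\max_i|\xi(b_i)|\le K'\}$. The exponential factor is bounded where $Y\neq0$, so
$$
\mathbb E\nu_{y,\mathbf j}\ge c\,m^{-H}\,\mathbb E\big[|X_y|\,1_{\Gamma_{y,\mathbf j}}\big].
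$$
Summing, and using (14) and $\sum_y|X_y|\ge V$, we find
$$
\sum_{y,\mathbf j}\mathbb E\nu_{y,\mathbf j}\ge c\,m^{-H}n^{d-1}. \tag{16}
$$

*Step 4: multiplicities.* By Proposition 1 and (15), each $x$ counted in (16) carries a cluster whose vertices are exactly $a,q_1,\dots,q_d$, and whose mass lies in $(m,2m)$. Its edges at $a$ have lengths comparable to $m^{j_i/n}$. Given a labeling of the vertices, (15) determines $\mathbf j$, and there are at most $2^d$ choices of $y$. Each cluster is therefore counted at most $2^d(d+1)!$ times.

Each of these clusters has a vertex in $Q$. Marking the vertices in turn by lexicographic rank shows that the expected number of clusters of the required mass and shape with a vertex in $Q$ is at most $d+1$ times their density. Both lower bounds now follow from (16). ∎

### 5.4 Proof of Propositions 1–3

#### Proposition 1

Let $D_0,\dots,D_{d+1}$ be disjoint closed balls such that every selection of one point from each of $D_0,\dots,D_d$ is affinely independent. There is at most one $x$ with $M_{D_0}(x)=\dots=M_{D_d}(x)$. Indeed, for any $x$ and $x'$ we have $M_{D_i}(x')-M_{D_i}(x)=-\bar q_i\cdot(x'-x)$ for some $\bar q_i\in D_i$. Two solutions would satisfy $(\bar q_i-\bar q_0)\cdot(x'-x)=0$ for all $i\le d$, which forces $x'=x$.

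Let $E$ be the event that this $x$ exists and that $M_{D_{d+1}}(x)$ takes the same value. Choose $\phi\in C_c^\infty$ equal to one on $D_{d+1}$ and to zero on the other balls. For each realization, $W^{z\phi}\in E$ for at most one real $z$. Fubini's theorem and (5) give $\mathbb P(E)=0$. A union over balls with rational centers and radii shows that no $\mathcal A(x)$ contains $d+1$ affinely independent points together with a further point. This proves the first claim.

The marked vertices of the clusters with mass in $(m,2m]$ form a stationary ergodic point process. By the ergodic theorem, their density in large balls converges almost surely to their intensity. For $q\in\mathcal A(x)$, the inequality $U_x(q)\le U_x(x)$ reads $|q-x|^2/2\le\psi(x)-\psi(q)$. Hence $|q-x|=o(|q|+|x|)$ at infinity, and counting by position gives the same limit. ∎

#### Proposition 2

Choose a cube $B_i\ni q_i$ from the grid of level $j_i$, with center $y_i$. The $d$ annuli
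$$
\{q:3s\kappa\ell_i\le|q-y_i|\le(3s+1)\kappa\ell_i\},\qquad s=1,\dots,d,
$$
are separated by at least $2\kappa\ell_i$. There are at most $d-1$ later cubes, each of diameter at most $\kappa\ell_i$, so some annulus meets none of them. The corresponding bump is constant on each later cube, and equals $\ell_i^\beta$ on $B_i$. This gives a pattern.

Now let $\pi$ be any pattern of the cluster. For $l<i$,
$$
|q_l-y_i|>\tfrac12(1-\kappa)\ell_i\ge(3d+1)\kappa\ell_i,
$$
so $b_i(q_l)=0$. Thus $h=\sum_iz_ib_i$ is nonnegative and vanishes at $q_0$, and $q_0$ is a global minimizer of $U_x+h$.

On $B_l$, the bumps with $i\le l$ are constant, while those with $i>l$ are nonnegative and vanish at $q_l$. Hence $q_l$ minimizes $U_x+h$ over $B_l$, and its value exceeds the global minimum by $(Tz)_l$. Conditions 1–3 hold with $a_l=q_l$. ∎

#### Proposition 3

By (3), $U_x-M(x)\ge\lambda_i(x)b_i$ on $S_i$, with equality at $q_i$. The supports are disjoint and do not contain $a$, which proves the first claim.

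Locally on $\mathcal O$, the denominators in (3) are bounded away from zero and Lipschitz in $x$, uniformly in $q\in S_i$. So $1/\lambda_i$ is positive and locally Lipschitz, and the same holds for $\lambda_i$.

Suppose that $M$ and $\lambda$ are differentiable at $x$. The function
$$
x'\mapsto U_{x'}(q_i)-M(x')-\lambda_i(x')\,b_i(q_i)
$$
is nonnegative and vanishes at $x$, so its gradient there is zero. This gives $\nabla\lambda_i(x)=(a-q_i)/b_i(q_i)$, and the formula for the determinant follows. ∎
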